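\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
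\renewcommand{\Im}{\operatorname{Im}}

\title[Partially periodic Schr\"odinger operators]{Absolute continuity for partially periodic Schr\"odinger operators with short-range, critically-singular potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Schr\"odinger operator on $\R^n$ whose potential is periodic in some variables and decays in the remaining variables $x$ models a crystalline wire or layer in empty space. We show that its spectrum is purely absolutely continuous as soon as the potential decays like $|x|^{-\sigma}$ with $\sigma>1$. Local singularities of class $L^{n/2}$ if $n\geq3$, or $L^q$ with $q>1$ if $n=2$, are allowed, and so is a variable density. Filonov and Klopp reached this conclusion under super-exponential decay. For bounded short-range potentials Filonov excluded eigenvalues, but not singular continuous spectrum.

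We adapt to complex quasimomenta the refinement of the Kenig--Ruiz--Sogge estimate that Ca\~nizares, Caro, Parissis and Zacharopoulos devised for an inverse problem with critical potentials. This leads to an estimate at real quasimomenta whose constant has an integrable logarithm. We then prove that singular spectrum would produce a branch of eigenvalues so flat that the same logarithmic integral diverges.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the spectral type of Schr\"odinger operators whose coefficients are periodic along a subspace and decay away from it.

The precise setting is the following. Let $m,d\geq1$ and $n=m+d$, and write the points of $\R^n$ as $(x,y)\in\R^m\times\R^d$. Given a lattice $\Gamma\subset\R^d$ of rank $d$, set
\[
\T\coloneqq\R^d/\Gamma,\qquad M\coloneqq\R^m\times\T,\qquad \cC_j\coloneqq\big(j+[0,1)^m\big)\times\T\quad(j\in\Z^m).
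\]
We consider
\begin{equation}\label{eq:H}
\cH=\varrho^{-1}(-\Delta+V)\qquad\text{in}\quad L^2(\R^n,\varrho\,\dd x\,\dd y),
\end{equation}
that is, the self-adjoint operator of the form $\int|\nabla u|^2+V|u|^2$ with domain $H^1(\R^n)$. The functions $V$ and $\varrho$ are real and $\Gamma$-periodic in $y$, and $\varrho$ is bounded above and below by positive constants. Throughout we assume that
\begin{equation}\label{eq:hyp}
\|V\|_{L^q(\cC_j)}+\|\varrho-1\|_{L^q(\cC_j)}\leq C(1+|j|)^{-\sigma},\qquad j\in\Z^m,
\end{equation}
where $\sigma>1$, and $q\geq n/2$ if $n\geq3$ or $q>1$ if $n=2$. The choice $\varrho=1$ gives the Schr\"odinger operator, and $V=0$ gives the scalar model of an open periodic waveguide.

The question we consider is whether the spectrum of $\cH$ is purely absolutely continuous. For Schr\"odinger operators that are periodic in all variables, Thomas \cite{Th} gave an affirmative answer, and Shen \cite{Sh} extended it to the scale-invariant class $L^{n/2}_{\mathrm{loc}}$. In the partially periodic case, Filonov and Klopp \cite{FK} proved absolute continuity for bounded potentials with \emph{super-exponential decay} in $x$.

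Later, Filonov \cite{Fi} showed that there are no eigenvalues if $|V(x,y)|\leq C(1+|x|)^{-\sigma}$ with $\sigma>1$. This leaves open whether a potential with power decay can create singular continuous spectrum. We know of no earlier result that excludes it, whatever the power. Our main theorem does so in the whole short-range class, and at the critical local integrability.

\begin{theorem}\label{th:ac}\sl
Let $m,d\geq1$, and let $V$ and $\varrho$ be as above and satisfy \eqref{eq:hyp} with $\sigma>1$. Then the spectrum of $\cH$ is purely absolutely continuous.
\end{theorem}

For instance, the theorem applies to $V(x,y)=\sum_{g\in\Gamma}v(x,y-g)$ whenever $v\in L^q_{\mathrm{loc}}(\R^n)$ is real and decays at infinity like a power larger than $d+1$. In $\R^3$ this includes chains and layers of atoms with polarization or van der Waals tails.

Theorem~\ref{th:ac} is a consequence of a statement about guided waves. By the Bloch decomposition, $\cH$ is the direct integral of the operators
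\[
\cH(k)=\varrho^{-1}\big(-\Delta_x+(D_y+k)^2+V\big)\quad\text{on } M,\qquad D_y=-i\nabla_y,\quad k\in\R^d.
\]
The numbers $|k+\nu|^2$, with $\nu$ in the dual lattice $\Gamma^*$, are the \emph{thresholds} of $\cH(k)$. We call an eigenfunction of $\cH(k)$ a \emph{guided state} if its eigenvalue is not a threshold. That eigenvalue may be embedded in the continuous spectrum. The next theorem says that guided states almost never have zero group velocity.

\begin{theorem}\label{th:vel}\sl
Under the assumptions of Theorem~\ref{th:ac}, let $\gamma\in\Gamma\setminus\{0\}$, $e=\gamma/|\gamma|$ and $k_*\in\R^d$. Then, for almost every $t\in\R$, every guided state $\psi$ of $\cH(k_*+te)$ satisfies
\[
\int_M\overline{\psi}\;e\cdot(D_y+k_*+te)\psi\neq0.
\]
\end{theorem}

\medskip
\noindent\textbf{Outline of the proof.}
Singular spectrum of $\cH$ would give a set $S$ of positive measure on a line $k_0+te$, and eigenvalues $\lambda(t)$ of $\cH(k_0+te)$, $t\in S$, with $\lambda'=0$ on $S$. In the fully periodic case $\lambda$ is analytic, hence constant, and one concludes by moving $t$ far into the complex plane.

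The first obstruction is that embedded eigenvalues are not covered by analytic perturbation theory. In \cite{FK} analyticity is restored by continuing the free resolvent through the continuous spectrum. The continued kernel grows exponentially in $x$, which is why super-exponential decay is required. A second obstruction appears at the exponent $q=n/2$, where the Kenig--Ruiz--Sogge estimate is scale invariant and gives no smallness as $\Im t\to\infty$.

Ca\~nizares, Caro, Parissis and Zacharopoulos \cite{CCPZ} met the same pair of difficulties in the initial-to-final-state inverse problem, where super-exponential decay had been assumed in \cite{CR}. They use only waves that do not grow. To handle critical potentials, they prove the resolvent estimate from a sum of two Lebesgue spaces, weighted by the large parameter, to its dual, and they split the potential according to its height. We take both ideas from their paper; related spaces occur in \cite{CG}. In our version the second summand is $L^2$. It absorbs the commutators that arise when the Euclidean estimate is transplanted to $M$, and it makes a critical potential small when $\Im t$ is large.

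To avoid growing kernels we let $t$ enter only the upper half-plane, where the free resolvent is a bounded operator. Passing back to the real axis, we obtain
\begin{equation}\label{eq:intro1}
|\Theta(t)|\,\|u\|\lesssim\big\|\big(\cH(k_0+te)-\lambda(0)\big)u\big\|,\qquad\text{with}\quad\int\log|\Theta(t)|\,\dd t>-\infty,
\end{equation}
in suitable weighted norms. This is a quantitative form of the theorem of \cite{Fi}. We claim no novelty for the one-sided continuation, which is in the spirit of Faddeev \cite{Fa}, or for its use against eigenvalues.

Estimate \eqref{eq:intro1} concerns a single energy, so by itself it cannot rule out singular continuous spectrum. The main new step is a substitute for the analyticity of $\lambda$. Guided states decay exponentially, so cutting them off at $|x|=R$ costs $e^{-cR}$. For functions supported in $|x|\leq R$, perturbation theory converges when $|t|\lesssim1/R$. Thus on such an interval $\lambda$ is within $e^{-cR}$ of a holomorphic function. If $\lambda'=0$ on $S$ and $0$ is a density point of $S$, this forces
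\begin{equation}\label{eq:intro2}
|\lambda(t)-\lambda(0)|\leq Ce^{-c/|t|},\qquad t\in S.
\end{equation}
Since $\int_S\dd t/|t|=\infty$, the estimates \eqref{eq:intro1} and \eqref{eq:intro2} are incompatible.

Several auxiliary arguments are classical. We follow Agmon \cite{Ag} for the spectral theory of a single $\cH(k)$, and the exponential decay of embedded eigenfunctions is a phenomenon found by Froese and Herbst \cite{FH}. We include proofs because of the singularities of $V$.

Partially periodic problems have also been studied for surface scattering \cite{DS}, periodic boundary conditions \cite{FS}, leaky wires \cite{EF} and the Maxwell operator \cite{FK2}; see the survey \cite{Ku}. Hoang and Radosz \cite{HR} excluded eigenvalues for line defects in a periodic planar medium. Our results do not cover a periodic background, and we make no claim for $\sigma\leq1$.

Section~\ref{sec:pre} fixes notation and recalls the Euclidean estimates that we use. Section~\ref{sec:complex} contains the refined Kenig--Ruiz--Sogge estimate on $M$ and the proof of \eqref{eq:intro1}. In Section~\ref{sec:guided} we study guided states and prove \eqref{eq:intro2}. The two theorems are deduced in Section~\ref{sec:proof}.

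\section{Preliminaries: Function spaces, Bloch decomposition and resolvent estimates}\label{sec:pre}

We write $\jx=(1+|x|^2)^{1/2}$, $\langle u,v\rangle=\int_Mu\overline v$ and $\|u\|_\varrho^2=\langle\varrho u,u\rangle$. The brackets also denote dual pairings. Function spaces are over $M$ unless another domain is indicated. For $\alpha\in\R$, the space $H^l_\alpha$ has the norm $\|\jx^\alpha u\|_{H^l}$, and we put $L^2_\alpha=H^0_\alpha$ and $H^1_\infty=\bigcap_\alpha H^1_\alpha$. We use freely that multiplication by a bounded Lipschitz function is bounded on $H^{\pm1}$.

By H\"older's inequality on each cell, we may assume that $q=n/2$ if $n\geq3$ and $1<q<2$ if $n=2$. We define $p$, and fix $s$, by
\[
\frac1q+\frac2p=1,\qquad \frac12<s<\frac\sigma2.
\]
Let $\|u\|_{\ell^2L^p}^2=\sum_j\|u\|_{L^p(\cC_j)}^2$, and similarly for the conjugate exponent $p'$. The Sobolev and H\"older inequalities give
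\begin{equation}\label{eq:holder}
H^1\hookrightarrow\ell^2L^p,\qquad\ell^2L^{p'}\hookrightarrow H^{-1},\qquad\|Wu\|_{\ell^2L^{p'}}\leq\sup_j\|W\|_{L^q(\cC_j)}\|u\|_{\ell^2L^p}.
\end{equation}
For $\lambda\in\C$ we set $W_\lambda\coloneqq V-\lambda(\varrho-1)$.

\begin{lemma}\label{lem:W}\sl
Multiplication by $W_\lambda$ is bounded from $H^1_\alpha$ to $H^{-1}_{\alpha+\sigma}$ for every $\alpha$. Given $\sigma'<\sigma$ and $\ve>0$, we can write $\jx^{\sigma'}W_\lambda=W'+W''$, where $W'$ is bounded and compactly supported and $\|W''u\|_{H^{-1}}\leq\ve\|u\|_{H^1}$. In particular, $W_\lambda:H^1_{-s}\to H^{-1}_s$ is compact.
\end{lemma}

\begin{proof}
The first claim is \eqref{eq:holder} for $\jx^\sigma W_\lambda$. Let $W'$ be the restriction of $\jx^{\sigma'}W_\lambda$ to the set where $|x|\leq R$ and $|W_\lambda|\leq R$. Then $\sup_j\|W''\|_{L^q(\cC_j)}\to0$ as $R\to\infty$, by \eqref{eq:hyp} for large $j$ and by dominated convergence for the finitely many remaining $j$. Compactness follows from Rellich's theorem on taking $\sigma'=2s$.
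\end{proof}

The same splitting shows that $V$ is infinitesimally form bounded, on $M$ and on $\R^n$. Hence $\cH$ and $\cH(k)$ are well defined.

\subsection{The Bloch decomposition}
Let $\Gamma^*=\{\nu:\nu\cdot g\in2\pi\Z\text{ for all }g\in\Gamma\}$. For $k\in\C^d$ and $\lambda\in\C$ we define operators from $H^1$ to $H^{-1}$ by
\[
L(k)\coloneqq-\Delta_x+(D_y+k)\cdot(D_y+k),\qquad A(k,\lambda)\coloneqq L(k)+V-\lambda\varrho=L(k)-\lambda+W_\lambda.
\]
For real $k$ and $\lambda$, the operator $A(k,\lambda)$ is symmetric, and its kernel in $H^1$ is the eigenspace $\cE(k,\lambda)$ of $\cH(k)$ at $\lambda$.

The operator $\cH$ is unitarily equivalent to the direct integral of $\cH(k)$ over a fundamental cell of $\Gamma^*$. For a Borel set $\mathcal N\subset\R$, the family of projections $\ind_{\mathcal N}(\cH(k))$ is measurable, and its direct integral corresponds to $\ind_{\mathcal N}(\cH)$; see \cite[\S XIII.16]{RS}.

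From now on $\gamma\in\Gamma\setminus\{0\}$ and $e=\gamma/|\gamma|$ are fixed. With $\pp_k\coloneqq e\cdot(D_y+k)$ we have
\begin{equation}\label{eq:expand}
A(k+te,\lambda+\mu)=A(k,\lambda)+2t\,\pp_k+t^2-\mu\varrho.
\end{equation}

\subsection{The estimates of Kenig--Ruiz--Sogge, Agmon and H\"ormander}
We regard $e$ as the vector $(0,e)\in\R^n$ and set $P_\tau(\xi)=(\xi+i\tau e)\cdot(\xi+i\tau e)$. Then
\begin{equation}\label{eq:KRS}
\|v\|_{L^p(\R^n)}\lesssim\|P_\tau(D)v\|_{L^{p'}(\R^n)},\qquad v\in\mathcal S(\R^n),\quad\tau\geq1,
\end{equation}
uniformly in $\tau$. For $n\geq3$ this is a case of the uniform Sobolev inequality of \cite[\S2]{KRS}. For $n=2$ we have $|P_\tau(\xi)|=|\xi-\tau e^\perp|\,|\xi+\tau e^\perp|$. Hence $\|1/P_\tau\|_{L^q(\R^2)}=C\tau^{2/q-2}\leq C$, and \eqref{eq:KRS} follows from the Hausdorff--Young inequality.

We need two facts from \cite[Theorems 3.2 and 4.1]{Ag}. They hold on $\R^m$ for every $m\geq1$, every $\alpha>1/2$ and every $E>0$.
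\begin{itemize}
\item[(A1)] The map $\zeta\mapsto(-\Delta-\zeta)^{-1}\in\mathcal L(L^2_\alpha,H^2_{-\alpha})$ extends norm-continuously to $(0,\infty)$ from each of the two half-planes. Moreover, for $g\in L^2_\alpha$,
\[
\Im\big\langle(-\Delta-E-i0)^{-1}g,g\big\rangle=\frac{\pi}{2\sqrt E}\int_{|\xi|^2=E}|\widehat g|^2.
\]
\item[(A2)] If $g\in L^2_\alpha$ and $\widehat g$ has zero trace on $\{|\xi|^2=E\}$, then $(-\Delta-E-i0)^{-1}g\in H^2_{\alpha-1}$.
\end{itemize}

Finally, for $E>0$, $j>0$ and $v\in C_c^\infty(\R^m\setminus\{0\})$ we have \cite[Proposition 14.7.1]{Ho}
\begin{equation}\label{eq:Hor}
2jE\int_{\R^m}|x|^j|v|^2\leq\int_{\R^m}|x|^{j+2}|(\Delta+E)v|^2.
\end{equation}
To see this, put $|x|=\exp r$ and $\tilde v=|x|^{(j+m-2)/2}v$. The right-hand side becomes the squared norm in $L^2(\R\times\mathbb S^{m-1})$ of
\[
\big(\partial_r^2+\Delta_{\mathbb S^{m-1}}+c+E\exp(2r)\big)\tilde v-j\,\partial_r\tilde v,
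\]
with $c$ a real constant, and the cross term equals the left-hand side. By density, \eqref{eq:Hor} holds for every $v\in\bigcap_\alpha H^2_\alpha(\R^m)$ that vanishes near the origin.

\subsection{The free resolvent on the cylinder}\label{sub:free}
We call $(k_0,\lambda_0)\in\R^d\times\R$ \emph{regular} if $\lambda_0$ is not a threshold of $\cH(k_0)$. Fix such a pair; constants may depend on it. If $u=\sum_{\nu\in\Gamma^*}u_\nu(x)e^{i\nu\cdot y}$, then $L(k)-\lambda$ acts on $u_\nu$ as $-\Delta_x-E_\nu(k,\lambda)$, where
\[
E_\nu(k,\lambda)\coloneqq\lambda-(k+\nu)\cdot(k+\nu).
\]
We say that $\nu$ is \emph{open} if $E_\nu(k_0,\lambda_0)>0$. Let $\sQ$ be the projection onto the finitely many open modes. It commutes with $L(k)$ and with multiplication by functions of $x$. We set
\[
c_0\coloneqq1+|\lambda_0|,\qquad B(k,\lambda)\coloneqq L(k)-\lambda+c_0\sQ,\qquad B\coloneqq B(k_0,\lambda_0).
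\]
Since the pair is regular, $\langle Bu,u\rangle\gtrsim\|u\|_{H^1}^2$.

\begin{lemma}\label{lem:B}\sl
There is $a_0\in(0,1]$ such that
\[
\|wB^{-1}f\|_{H^1}\lesssim\|wf\|_{H^{-1}},
\]
uniformly over all locally Lipschitz $w:\R^m\to[1,\infty)$ with $|\nabla w|\leq a_0w$.
\end{lemma}

\begin{proof}
Let $u=B^{-1}f$. If $w$ is bounded, then
\[
\Re\langle wf,wu\rangle=\langle B(wu),wu\rangle-\|u\nabla w\|_{L^2}^2\gtrsim\|wu\|_{H^1}^2
\]
for small $a_0$, which gives the claim. In general, apply this to $\min(w,R)$ and let $R\to\infty$. The quotients $\min(w,R)/w$ are uniformly bounded and uniformly Lipschitz.
\end{proof}

Taking $w=(1+c|x|)^\alpha$ with $c$ small, we see that $B:H^1_\alpha\to H^{-1}_\alpha$ is an isomorphism for every $\alpha\geq0$. Therefore $B(k,\lambda)^{-1}\in\mathcal L(H^{-1}_s,H^1_s)$ exists and is holomorphic for complex $(k,\lambda)$ near $(k_0,\lambda_0)$.

Suppose in addition that $\Im E_\nu(k,\lambda)\neq0$ for every open $\nu$. Let $\cR(k,\lambda)$ act on the open mode $\nu$ as $(-\Delta_x-E_\nu(k,\lambda))^{-1}$. For $f\in H^{-1}_s$, the unique solution in $H^1$ of $(L(k)-\lambda)u=f$ is
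\begin{equation}\label{eq:G}
G(k,\lambda)f=B(k,\lambda)^{-1}f+c_0\,\cR(k,\lambda)\,\sQ B(k,\lambda)^{-1}f.
\end{equation}

\begin{remark}\label{rem:bv}
Let $(k,\lambda)$ range over a set, close to $(k_0,\lambda_0)$, on which $\Im E_\nu$ has a fixed sign for each open $\nu$. By (A1) and \eqref{eq:G}, the map $G$ extends continuously to the closure of this set, with values in $\mathcal L(H^{-1}_s,H^1_{-s})$. The sign is allowed to depend on $\nu$.
\end{remark}

\section{An estimate from complex quasimomenta}\label{sec:complex}

Throughout this section $k_0\in\R^d$ satisfies $k_0\cdot\gamma\notin2\pi\Z$. We put $\beta_\nu=(k_0+\nu)\cdot e$. Since $\nu\cdot\gamma\in2\pi\Z$, we have
\[
\beta\coloneqq\inf_{\nu\in\Gamma^*}|\beta_\nu|>0.
\]

\subsection{A refined Kenig--Ruiz--Sogge estimate on the cylinder}
Following the construction in \cite[\S3.2]{CCPZ}, for $\tau\geq1$ we define $X_\tau=\ell^2L^{p'}+L^2$ and $X_\tau^*=\ell^2L^p\cap L^2$, with the norms
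\begin{align*}
\|f\|_{X_\tau}&\coloneqq\inf\big\{\|g\|_{\ell^2L^{p'}}+\tau^{-1/2}\|h\|_{L^2}:f=g+h\big\},\\
\|u\|_{X_\tau^*}&\coloneqq\max\big\{\|u\|_{\ell^2L^p},\ \tau^{1/2}\|u\|_{L^2}\big\}.
\end{align*}
Then $|\langle f,u\rangle|\leq\|f\|_{X_\tau}\|u\|_{X_\tau^*}$ and $H^1\subset X_\tau^*$. We first record that the potential is small in this scale.

\begin{lemma}\label{lem:small}\sl
Let $\lambda_0\in\R$ and $U=V-\lambda_0\varrho$. Set $\Omega_\tau=\{|U|>\tau^{1/2}\}$ and
\[
\|U\|_\tau\coloneqq\sup_j\|U\ind_{\Omega_\tau}\|_{L^q(\cC_j)}+\tau^{-1/2}.
\]
Then $\|Uu\|_{X_\tau}\leq\|U\|_\tau\|u\|_{X_\tau^*}$, and $\|U\|_\tau\to0$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
For the inequality, take $g=U\ind_{\Omega_\tau}u$ and $h=Uu-g$, and use \eqref{eq:holder}. For large $\tau$ we have $|U|\leq2|V|$ and $|V|>\tau^{1/2}/2$ on $\Omega_\tau$. The limit then follows as in Lemma~\ref{lem:W}.
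\end{proof}

The next lemma adds an $L^2$ summand to the right-hand side of \eqref{eq:KRS}.

\begin{lemma}\label{lem:euclid}\sl
Let $\tau\geq1$ and $v\in L^2(\R^n)$, and assume that $P_\tau(D)v=g+h$ with $g\in L^{p'}(\R^n)$ and $h\in L^2(\R^n)$. Then
\[
\|v\|_{L^p(\R^n)}\lesssim\|g\|_{L^{p'}(\R^n)}+\tau^{-1/2}\|h\|_{L^2(\R^n)}+\tau^{1/2}\|v\|_{L^2(\R^n)}.
\]
\end{lemma}

\begin{proof}
Write $\xi_e=\xi\cdot e$. Fix a real $\theta_1\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$, put $\theta_0=1-\theta_1$, and define
\[
b_l(\xi)\coloneqq\frac{\theta_l(\xi_e)}{P_\tau(\xi+le)},\qquad l\in\{0,1\}.
\]
The imaginary part of the denominator is $2\tau(\xi_e+l)$, so $b_l$ is smooth with bounded derivatives. The multiplier $\theta_l(\xi_e)$ is bounded on $L^{p'}$, and \eqref{eq:KRS} is invariant under modulation. Hence $b_l(D):L^{p'}\to L^p$ is bounded uniformly in $\tau$, and by duality so is $\overline{b_l}(D)$. Next,
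\[
|b_l|^2=\frac1{4i\tau}\,\frac{\theta_l(\xi_e)}{\xi_e+l}\,\big(\overline{b_l}-b_l\big).
\]
The function $r\mapsto\theta_l(r)/(r+l)$ belongs to $H^1(\R)$, so it is the Fourier transform of an integrable function and defines a multiplier on $L^p(\R^n)$. It follows that $\|b_l(D)b_l(D)^*\|_{L^{p'}\to L^p}\lesssim\tau^{-1}$, that is,
\[
\|b_l(D)\|_{L^2\to L^p}\lesssim\tau^{-1/2}.
\]
To conclude, apply to $v$ the identity
\[
1=\big(b_0(\xi)+b_1(\xi)\big)P_\tau(\xi)+b_1(\xi)\,(2\xi_e+1+2i\tau),
\]
and note that the last factor is $O(\tau)$ on the support of $b_1$.
\end{proof}

We can now transplant the estimate to $M$. The localization errors have exactly the size that the $L^2$ summand tolerates.

\begin{proposition}\label{pr:KRS}\sl
Let $\tau\geq1$ and $u\in H^1$, and assume that $f=L(k_0+i\tau e)u$ belongs to $X_\tau$. Then, uniformly in $\tau$,
\[
\|u\|_{X_\tau^*}\lesssim\|f\|_{X_\tau}.
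\]
\end{proposition}

\begin{proof}
The symbol of $L(k_0+i\tau e)$ is $|\xi|^2+|k_0+\nu|^2-\tau^2+2i\tau\beta_\nu$. The operator
\[
Ju(x,y)\coloneqq\frac{i}{\exp(ik_0\cdot\gamma)-1}\int_0^{|\gamma|}\exp(ir\,k_0\cdot e)\,u(x,y+re)\,\dd r
\]
multiplies the mode $\nu$ by $1/\beta_\nu$. By Minkowski's inequality it is bounded on $X_\tau^*$, uniformly in $\tau$. We have
\[
\Im\langle f,Ju\rangle=2\tau\|u\|_{L^2}^2,\qquad\Re\langle f,u\rangle=\|\nabla_xu\|_{L^2}^2+\|(D_y+k_0)u\|_{L^2}^2-\tau^2\|u\|_{L^2}^2.
\]
Consequently,
\begin{equation}\label{eq:energy}
\tau\|u\|_{L^2}^2+\tau^{-1}\|\nabla u\|_{L^2}^2\lesssim\|f\|_{X_\tau}\|u\|_{X_\tau^*}.
\end{equation}

Write $f=g+h$, and regard $u,g,h$ as periodic functions on $\R^n$. Choose $\chi\in C_c^\infty(\R^n)$ equal to $1$ on the product of $[0,1]^m$ and a fundamental cell of $\Gamma$. Put $\chi_j(x,y)=\chi(x-j,y)$ and $v_j=\chi_je^{ik_0\cdot y}u$. Then
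\[
P_\tau(D)v_j=\chi_je^{ik_0\cdot y}(g+h)+h_j,\qquad|h_j|\lesssim\big(\tau|u|+|\nabla u|\big)\ind_{\operatorname{supp}\chi_j}.
\]
We apply Lemma~\ref{lem:euclid} to each $v_j$, take the $\ell^2$ norm in $j$, and take the infimum over $g$ and $h$. This gives
\[
\|u\|_{\ell^2L^p}\lesssim\|f\|_{X_\tau}+\tau^{1/2}\|u\|_{L^2}+\tau^{-1/2}\|\nabla u\|_{L^2}.
\]
Together with \eqref{eq:energy} we get $\|u\|_{X_\tau^*}\lesssim\|f\|_{X_\tau}+\|f\|_{X_\tau}^{1/2}\|u\|_{X_\tau^*}^{1/2}$. As $\|u\|_{X_\tau^*}$ is finite, the claim follows.
\end{proof}

\begin{corollary}\label{cor:thomas}\sl
Let $\lambda_0\in\R$. For all sufficiently large $\tau$, the operator $A(k_0+i\tau e,\lambda_0)$ is injective on $H^1$.
\end{corollary}

\begin{proof}
An element $u$ of the kernel satisfies $L(k_0+i\tau e)u=-Uu$. Proposition~\ref{pr:KRS} and Lemma~\ref{lem:small} give $\|u\|_{X_\tau^*}\lesssim\|U\|_\tau\|u\|_{X_\tau^*}$, and $\|U\|_\tau\to0$.
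\end{proof}

\subsection{A logarithmic integral on the real axis}
We now carry this information back to real quasimomenta.

\begin{proposition}\label{pr:log}\sl
Let $(k_0,\lambda_0)$ be regular, with $k_0\cdot\gamma\notin2\pi\Z$. There are $\eta>0$ and a continuous function $\Theta:[-\eta,\eta]\to\C$ with $\log|\Theta|\in L^1(-\eta,\eta)$ such that
\[
|\Theta(t)|\,\|u\|_{H^1_{-s}}\lesssim\|A(k_0+te,\lambda_0)u\|_{H^{-1}_s}
\]
for all $t\in[-\eta,\eta]$ and $u\in H^1_s$.
\end{proposition}

\begin{proof}
Let $\Sigma=\{z\in\C:|\Re z|<\beta,\ \Im z>0\}$. For $z\in\Sigma$,
\[
\Im E_\nu(k_0+ze,\lambda_0)=-2\,\Im z\,(\beta_\nu+\Re z).
\]
This has the sign of $-\beta_\nu$ and is bounded away from zero uniformly in $\nu$. Hence $L(k_0+ze)-\lambda_0:H^1\to H^{-1}$ has an inverse $G(z)$, holomorphic in $\Sigma$. By Remark~\ref{rem:bv}, $G$ extends continuously in $\mathcal L(H^{-1}_s,H^1_{-s})$ to a closed half-disc $\mathbb D^+=\{|z|\leq2\eta,\ \Im z\geq0\}$.

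The operators $K(z)=G(z)W_{\lambda_0}$ are compact on $H^1_{-s}$ by Lemma~\ref{lem:W}. For $u\in H^1_s$ we have
\begin{equation}\label{eq:LS}
(\Id+K(z))u=G(z)A(k_0+ze,\lambda_0)u
\end{equation}
in $\Sigma$, and therefore in $\mathbb D^+$ by continuity.

If $u\in H^1_{-s}$ and $(\Id+K(i\tau))u=0$, then $W_{\lambda_0}u\in H^{-1}$. So $u\in H^1$ and $A(k_0+i\tau e,\lambda_0)u=0$. By Corollary~\ref{cor:thomas}, $\Id+K(i\tau)$ is injective, hence invertible, for large $\tau$. The analytic Fredholm theorem shows that $\Id+K(z)$ is invertible outside a discrete subset of $\Sigma$.

Choose a finite-rank operator $K_0$ and shrink $\eta$ so that $\|K(z)-K_0\|\leq1/2$ on $\mathbb D^+$. With $Y(z)=(\Id+K(z)-K_0)^{-1}$ we have
\[
\Id+K(z)=\big(\Id+K_0Y(z)\big)Y(z)^{-1}.
\]
The first factor preserves the range of $K_0$ and induces the identity on the quotient. Let $\Theta(z)$ be the determinant of its restriction to that range. Then $\Id+K(z)$ is invertible exactly when $\Theta(z)\neq0$, and Cramer's rule gives
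\[
|\Theta(z)|\,\|u\|_{H^1_{-s}}\lesssim\|(\Id+K(z))u\|_{H^1_{-s}},\qquad z\in\mathbb D^+.
\]
With \eqref{eq:LS}, this proves the estimate.

The function $\Theta$ is continuous on $\mathbb D^+$, holomorphic inside, and not identically zero. A nonzero function in the disc algebra has integrable logarithm on the circle. Since a conformal map of $\mathbb D^+$ onto the disc is bi-Lipschitz on $[-\eta,\eta]$, we conclude that $\log|\Theta|\in L^1(-\eta,\eta)$.
\end{proof}

\section{Guided states}\label{sec:guided}

\subsection{Decay at infinity}
In this subsection $(k_0,\lambda_0)$ is any regular pair. We abbreviate $W=W_{\lambda_0}$, $L=L(k_0)$, $A=A(k_0,\lambda_0)$ and $\cE=\cE(k_0,\lambda_0)$. By Remark~\ref{rem:bv}, the map $\zeta\mapsto G(k_0,\zeta)$ extends continuously to a closed upper half-disc centred at $\lambda_0$. We denote by $G^+$ and $\cR^+$ the boundary values of $G$ and $\cR$ at $\lambda_0$.

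\begin{lemma}\label{lem:kernel}\sl
The kernel of $\Id+G^+W$ in $H^1_{-s}$ equals $\cE$ and is contained in $H^1_\infty$.
\end{lemma}

\begin{proof}
If $\psi\in\cE$, then
\[
-G(k_0,\lambda_0+i\ve)W\psi=\psi+i\ve(L-\lambda_0-i\ve)^{-1}\psi.
\]
The last term tends to $0$ in $L^2$ as $\ve\downarrow0$, because $L$ has no eigenvalues. So $\psi$ belongs to the kernel.

Conversely, let $u=-G^+f$ with $f=Wu$, and put $g=\sQ B^{-1}f\in H^1_s$. By \eqref{eq:G},
\begin{equation}\label{eq:split}
-u=B^{-1}f+c_0\cR^+g.
\end{equation}
The numbers $\langle u,f\rangle$ and $\langle B^{-1}f,f\rangle$ are real, so $\langle\cR^+g,f\rangle$ is real. Since $\sQ f=(L-\lambda_0+c_0)g$, we have
\[
\langle\cR^+g,f\rangle=\|g\|_{L^2}^2+c_0\langle\cR^+g,g\rangle.
\]
By (A1), for every open $\nu$ the trace of $\widehat{g_\nu}$ on the sphere $|\xi|^2=E_\nu(k_0,\lambda_0)$ vanishes.

Now suppose that $u\in H^1_\alpha$ with $\alpha\geq-s$. Then $f\in H^{-1}_{\alpha+\sigma}$ and $g\in H^1_{\alpha+\sigma}$, where $\alpha+\sigma>1/2$. So (A2) and \eqref{eq:split} give $u\in H^1_{\alpha+\sigma-1}$. As $\sigma>1$, iteration yields $u\in H^1_\infty$. Finally, $Au=0$ by \eqref{eq:split}.
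\end{proof}

\begin{corollary}\label{cor:fibre}\sl
For every $k\in\R^d$, the operator $\cH(k)$ has no singular continuous spectrum.
\end{corollary}

\begin{proof}
Let $\lambda_0$ be neither a threshold nor an eigenvalue of $\cH(k)$. By Lemma~\ref{lem:kernel} and compactness, $\Id+G(k,\zeta)W_\zeta$ has a uniformly bounded inverse on $H^1_{-s}$ for $\zeta$ in an upper half-disc centred at $\lambda_0$. For $f\in L^2_s$ we have
\[
(\cH(k)-\zeta)^{-1}f=\big(\Id+G(k,\zeta)W_\zeta\big)^{-1}G(k,\zeta)(\varrho f).
\]
Thus $\langle\varrho(\cH(k)-\zeta)^{-1}f,f\rangle$ is bounded in that half-disc. By Stone's formula and the density of $L^2_s$, the spectrum is purely absolutely continuous near $\lambda_0$. The singular spectrum is therefore contained in a countable set.
\end{proof}

The following estimate provides both the exponential decay and the perturbation theory that we need. Fix $a=a_0/2$, with $a_0$ from Lemma~\ref{lem:B}, and define
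\[
w_N(x)\coloneqq\Big(\sum_{j=0}^N\frac{(a|x|)^j}{j!}\Big)^{1/2},\qquad N\geq1.
\]
Note that $|\nabla w_N|\leq\frac a2w_N$ and that $w_N$ increases to $e^{a|x|/2}$.

\begin{proposition}\label{pr:weighted}\sl
There are $C$ and $R_0$, independent of $N\geq1$, such that
\[
\|w_Nu\|_{H^1}\leq C\|\jx w_NAu\|_{H^{-1}}+C\|u\|_{L^2(|x|\leq R_0)},\qquad u\in H^1_\infty.
\]
\end{proposition}

\begin{proof}
Put $f=(L-\lambda_0)u$ and $\mathrm I=\|\jx w_Nf\|_{H^{-1}}$. Split $u=u'+u''$ with $u'=B^{-1}f$; both terms belong to $H^1_\infty$. Lemma~\ref{lem:B} with the weight $(1+a|x|)w_N$ gives
\begin{equation}\label{eq:u1}
\|\jx w_Nu'\|_{H^1}\lesssim\mathrm I.
\end{equation}
The second term satisfies
\[
Bu''=c_0\sQ u,\qquad(L-\lambda_0)u''=c_0\sQ u'.
\]
The first equation shows that $u''=\sQ u''$. With Lemma~\ref{lem:B} and \eqref{eq:u1}, it also gives
\begin{equation}\label{eq:u2}
\|w_Nu''\|_{H^1}\lesssim\mathrm I+\|w_Nu''\|_{L^2}.
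\end{equation}

Multiply \eqref{eq:Hor} by $a^j/j!$ and sum over $1\leq j\leq N$. Since $w_N^2\leq(1+a^{-1})(w_N^2-1)$ for $|x|\geq1$, we obtain
\[
\|w_Nv\|_{L^2(\R^m)}\lesssim\|\jx w_N(\Delta+E)v\|_{L^2(\R^m)}
\]
for $v\in\bigcap_\alpha H^2_\alpha(\R^m)$ vanishing on $|x|\leq1$, with a constant depending only on $a$ and $E>0$. We apply this to $v=\theta u''_\nu$, for each open $\nu$ and $E=E_\nu(k_0,\lambda_0)$. Here $\theta$ is smooth, vanishes for $|x|\leq1$, and equals $1$ for $|x|\geq2$. Using the second equation for $u''$, interior elliptic regularity and \eqref{eq:u1}, we get
\[
\|w_Nu''\|_{L^2}\lesssim\|\jx w_Nu'\|_{L^2}+\|u''\|_{H^1(|x|<2)}\lesssim\mathrm I+\|u\|_{L^2(|x|\leq3)}.
\]
Combining this with \eqref{eq:u1} and \eqref{eq:u2}, we find $\|w_Nu\|_{H^1}\lesssim\mathrm I+\|u\|_{L^2(|x|\leq3)}$.

Finally, $f=Au-Wu$. By Lemma~\ref{lem:W} with $\sigma'=1$, and since $w_N\leq e^{a|x|/2}$, for each $\ve>0$ we have
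\[
\|\jx Ww_Nu\|_{H^{-1}}\leq\ve\|w_Nu\|_{H^1}+C_\ve\|u\|_{L^2(|x|\leq R_\ve)}
\]
uniformly in $N$. The first term on the right is finite and can be absorbed.
\end{proof}

\begin{corollary}\label{cor:decay}\sl
The space $\cE$ is finite dimensional, and $e^{a|x|/2}\psi\in H^1$ for every $\psi\in\cE$. If $\Pi$ is the orthogonal projection of $L^2(M,\varrho)$ onto $\cE$, then
\begin{equation}\label{eq:semiF}
\|u\|_{H^1_{1/2}}\lesssim\|Au\|_{H^{-1}_{3/2}}+\|\Pi u\|_\varrho,\qquad u\in H^1_\infty.
\end{equation}
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:kernel}, Proposition~\ref{pr:weighted} applies to $\psi\in\cE$ and gives $\|w_N\psi\|_{H^1}\leq C\|\psi\|_{L^2(|x|\leq R_0)}$. Rellich's theorem shows that $\dim\cE<\infty$, and the decay follows by letting $N\to\infty$.

If \eqref{eq:semiF} fails, there are $u_j\in H^1_\infty$ of norm $1$ in $H^1_{1/2}$ for which the right-hand side tends to $0$. Any weak limit $u$ satisfies $Au=0$ and $\Pi u=0$, so $u=0$. Hence $u_j\to0$ in $L^2(|x|\leq R_0)$. This contradicts Proposition~\ref{pr:weighted} with $N=1$.
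\end{proof}

\subsection{Branches of eigenvalues}
Fix $k_*\in\R^d$ and write $k_t=k_*+te$. We first extract a well-behaved branch from an arbitrary choice of eigenvalues. We work with outer measure, so that no measurable selection is needed. Recall that almost every point of an arbitrary subset of $\R$ is a point of outer density one of that set.

\begin{lemma}\label{lem:select}\sl
Let $S_0\subset\R$ have positive outer measure. For $t\in S_0$, let $\lambda(t)$ be an eigenvalue of $\cH(k_t)$ that is not a threshold, with eigenspace $\cE_t$ and spectral projection $\Pi_t$. Then there are a set $S\subset S_0$ of positive outer measure, a Lipschitz function $\tilde\lambda:\R\to\R$ and an integer $N$ with the following properties.
\begin{enumerate}
\item[(i)] Every point of $S$ is a point of outer density one of $S$.
\item[(ii)] $\|e^{\jx/N}\psi\|_{H^1}\leq N\|\psi\|_\varrho$ for $t\in S$ and $\psi\in\cE_t$.
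\item[(iii)] For $t,t'\in S$, the map $\Pi_{t'}:\cE_t\to\cE_{t'}$ is bijective, and its inverse has norm at most $2$.
\item[(iv)] For $t\in S$ we have $\tilde\lambda(t)=\lambda(t)$, the derivative $\tilde\lambda'(t)$ exists, and
\[
2\langle\pp_{k_t}\psi,\psi\rangle=\tilde\lambda'(t)\|\psi\|_\varrho^2\qquad\text{for all }\psi\in\cE_t.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:decay}, for each $t\in S_0$ there is an integer $N\geq|t|$ for which (ii) holds. The finite-rank projections form a separable set in the operator norm. So $S_0$ is a countable union of sets on which $N$ is constant and $\|\Pi_t-\Pi_{t'}\|\leq1/2$. Let $S$ be one of them with positive outer measure. Then $\|\Pi_{t'}\phi\|_\varrho\geq\frac12\|\phi\|_\varrho$ for $\phi\in\cE_t$, and symmetrically in $t$ and $t'$. This gives (iii).

Let $t,t'\in S$, let $\psi\in\cE_{t'}$ with $\|\psi\|_\varrho=1$, and let $\phi_t\in\cE_t$ satisfy $\Pi_{t'}\phi_t=\psi$. Then $\langle\varrho\phi_t,\psi\rangle=1$, and $\phi_t$ is bounded in $H^1$ by (ii) and (iii). We pair $A(k_t,\lambda(t))\phi_t=0$ with $\psi$, and use \eqref{eq:expand} and the symmetry of $A(k_{t'},\lambda(t'))$. The result is
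\begin{equation}\label{eq:FH}
\lambda(t)-\lambda(t')=(t-t')\big\langle(2\pp_{k_{t'}}+t-t')\phi_t,\psi\big\rangle.
\end{equation}
Thus $\lambda$ is Lipschitz on $S$, and it has a Lipschitz extension $\tilde\lambda$ to $\R$. After removing a null set from $S$, property (i) holds and $\tilde\lambda$ is differentiable at every point of $S$.

Now let $t\to t'$ in $S$. Every weak limit of $\phi_t$ in $H^1$ belongs to $\cE_{t'}$ and is mapped to $\psi$ by $\Pi_{t'}$, so it equals $\psi$. Dividing \eqref{eq:FH} by $t-t'$ gives (iv).
\end{proof}

We will use the two-constants theorem in the following standard form.

\begin{lemma}\label{lem:two}\sl
There is an absolute constant $\kappa\in(0,1)$ with the following property. Let $F$ be holomorphic in $|z|<4\delta$, with values in a Banach space, and let $\|F\|\leq1$. If $\|F\|\leq\ve<1$ on a subset of $[-\delta,\delta]$ of outer measure at least $\delta$, then $\|F(z)\|\leq\ve^\kappa$ for $|z|\leq2\delta$.
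\end{lemma}

\begin{proof}
We may take $\delta=1$ and, by continuity, assume that the subset is closed. The function $\log\|F\|$ is subharmonic and nonpositive. Consider the arc $|z|=3$, $\pi/4\leq\arg z\leq3\pi/4$. Seen from its points, the subset has harmonic measure at least $c>0$ in the upper half of the disc $|z|<4$. So $\log\|F\|\leq c\log\ve$ on the arc. The Poisson inequality in $|z|<3$ gives the claim with $\kappa=c/20$.
\end{proof}

We come to the main estimate of this section. In the situation of Lemma~\ref{lem:select}, suppose that $0\in S$, and write $\lambda_0=\lambda(0)$ and $\mu(t)=\lambda(t)-\lambda_0$. Fix $\psi_0\in\cE_0$ with $\|\psi_0\|_\varrho=1$. For $t\in S$, let $\psi_t\in\cE_t$ be determined by $\Pi_0\psi_t=\psi_0$. Then
\begin{equation}\label{eq:psi}
\langle\varrho\psi_t,\psi_0\rangle=1,\qquad\|\psi_t\|_\varrho\geq1,\qquad\|e^{\jx/N}\psi_t\|_{H^1}\leq2N.
\end{equation}

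\begin{proposition}\label{pr:flat}\sl
Assume in addition that $\tilde\lambda'=0$ on $S$. Then there are $C,c>0$ such that
\[
|\mu(t)|\leq Ce^{-c/|t|}
\]
for all sufficiently small $t\in S\setminus\{0\}$.
\end{proposition}

\begin{proof}
Let $R$ be large and put $\ve=e^{-R/(4N)}$. All constants below are independent of $R$ and $t$. We write $\pp=\pp_{k_0}$. By \eqref{eq:FH},
\begin{equation}\label{eq:mu}
\mu(t)=\big\langle(2t\pp+t^2)\psi_t,\psi_0\big\rangle,\qquad|\mu(t)|\leq C|t|,\qquad t\in S.
\end{equation}

\medskip
\noindent\textbf{Step 1:} We construct a holomorphic left inverse on functions of bounded support. Let $\mathcal D_R$ be the closed subspace of $H^1_{1/2}$ formed by the functions supported in $|x|\leq R$. For complex $t$ and $\zeta$, define
\[
\mathcal P(t,\zeta):\mathcal D_R\to H^{-1}_{3/2}\oplus\cE_0,\qquad\mathcal P(t,\zeta)u\coloneqq\big(A(k_t,\lambda_0+\zeta)u,\ \Pi_0u\big).
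\]
By \eqref{eq:semiF}, $\mathcal P(0,0)$ is bounded below uniformly in $R$. Since it acts between Hilbert spaces, it has a left inverse $\mathcal Y_0$ with $\|\mathcal Y_0\|\leq C$. As $\jx\leq2R$ on the support of $u\in\mathcal D_R$, formula \eqref{eq:expand} gives
\[
\|\mathcal P(t,\zeta)-\mathcal P(0,0)\|\leq CR(|t|+|\zeta|),\qquad|t|\leq1.
\]
Hence there is $c_1>0$ such that, for $|t|,|\zeta|\leq\delta_0\coloneqq c_1/R$, a Neumann series defines
\[
\mathcal Y(t,\zeta)\coloneqq\big(\mathcal Y_0\mathcal P(t,\zeta)\big)^{-1}\mathcal Y_0.
\]
This is a holomorphic left inverse of $\mathcal P(t,\zeta)$, of norm at most $C$. We set $u(t,\zeta)\coloneqq\mathcal Y(t,\zeta)(0,\psi_0)$, so that $\|u(t,\zeta)\|_{H^1}\leq C$.

Let $\chi_R(x)=\chi(x/R)$, where $\chi$ is smooth, supported in $|x|\leq1$, and equal to $1$ for $|x|\leq1/2$. By \eqref{eq:psi} we have $\|\psi_t-\chi_R\psi_t\|_{H^1_{3/2}}\leq C\ve$ for $t\in S$. Therefore
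\[
\big\|\mathcal P(t,\mu(t))(\chi_R\psi_t)-(0,\psi_0)\big\|\leq C\ve.
\]
Applying $\mathcal Y(t,\mu(t))$, we obtain
\begin{equation}\label{eq:approx}
\|\psi_t-u(t,\mu(t))\|_{H^1}\leq C\ve\qquad\text{if } t\in S \text{ and } |t|,|\mu(t)|\leq\delta_0.
\end{equation}

\medskip
\noindent\textbf{Step 2:} We approximate the branch by a holomorphic one. The function
\[
\Phi(t,\zeta)\coloneqq\big\langle(2t\pp+t^2)u(t,\zeta),\psi_0\big\rangle
\]
is holomorphic and satisfies $|\Phi(t,\zeta)|\leq C|t|$. By Cauchy's inequality, $|\partial_\zeta\Phi|\leq C|t|/\delta_0$ for $|\zeta|\leq\delta_0/2$. We can thus fix $c_2\in(0,c_1/8)$ such that, with $\delta\coloneqq c_2/R$ and for $|t|<4\delta$, the map $\Phi(t,\cdot)$ sends the disc $|\zeta|\leq\delta_0/2$ into itself with Lipschitz constant at most $1/2$. By \eqref{eq:mu}, we may also require that $|\mu(t)|\leq\delta_0/2$ for $t\in S$ with $|t|<4\delta$.

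The fixed point $\Lambda(t)$ of $\Phi(t,\cdot)$ is holomorphic in $|t|<4\delta$, being a uniform limit of iterates, and $|\Lambda(t)|\leq C|t|$. Put $\Psi(t)\coloneqq u(t,\Lambda(t))$. For $t\in S$ with $|t|<4\delta$, the estimates \eqref{eq:mu} and \eqref{eq:approx} give $|\mu(t)-\Phi(t,\mu(t))|\leq C\ve$. By the contraction property, and Cauchy's inequality for $\partial_\zeta u$, it follows that
\begin{equation}\label{eq:close}
|\mu(t)-\Lambda(t)|\leq C\ve,\qquad\|\psi_t-\Psi(t)\|_{H^1}\leq CR\ve.
\end{equation}
Cauchy's inequality also gives $|\Lambda'|\leq C$ and $\|\Psi'\|_{H^1}\leq CR$ for $|t|\leq2\delta$.

\medskip
\noindent\textbf{Step 3:} We show that $\Lambda$ is almost constant. The residual
\[
F(t)\coloneqq A\big(k_t,\lambda_0+\Lambda(t)\big)\Psi(t)
\]
is holomorphic and bounded in $H^{-1}$ for $|t|<4\delta$. By \eqref{eq:close}, its norm is at most $CR\ve$ at the points of $S$. By Lemma~\ref{lem:select}(i), the set $S\cap[-r,r]$ has outer measure at least $r$ for all small $r$. Lemma~\ref{lem:two} and Cauchy's inequality therefore yield
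\[
\|F'(t)\|_{H^{-1}}\leq CR(R\ve)^\kappa,\qquad|t|\leq\delta.
\]

For $t\in S\cap[-\delta,\delta]$, we differentiate $F$ and pair with $\psi_t$. Since $A(k_t,\lambda(t))$ is symmetric and annihilates $\psi_t$,
\[
\langle F'(t),\psi_t\rangle=2\langle\pp_{k_t}\Psi(t),\psi_t\rangle-\Lambda'(t)\langle\varrho\Psi(t),\psi_t\rangle+\big(\mu(t)-\Lambda(t)\big)\langle\varrho\Psi'(t),\psi_t\rangle.
\]
By Lemma~\ref{lem:select}(iv) and the hypothesis, $\langle\pp_{k_t}\psi_t,\psi_t\rangle=0$. So \eqref{eq:close} shows that the first and third terms on the right are $O(R\ve)$. Moreover, $|\langle\varrho\Psi(t),\psi_t\rangle|\geq1/2$ for large $R$, by \eqref{eq:psi} and \eqref{eq:close}. Hence
\[
|\Lambda'(t)|\leq Ce^{-cR},\qquad t\in S\cap[-\delta,\delta].
\]

We apply Lemma~\ref{lem:two} once more, to $\Lambda'$ and with $\delta/2$ in place of $\delta$. This extends the last bound, with a smaller $c$, to all $|t|\leq\delta$. Since $\Lambda(0)=0$, we conclude from \eqref{eq:close} that
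\[
|\mu(t)|\leq Ce^{-cR}\qquad\text{for } t\in S,\quad|t|\leq c_2/R.
\]
The choice $R=c_2/|t|$ completes the proof.
\end{proof}

\section{The proofs of Theorems~\ref{th:ac} and~\ref{th:vel}}\label{sec:proof}

We first prove the statement about guided states, and then deduce absolute continuity from it.

\subsection{Proof of Theorem~\ref{th:vel}}
Suppose that the set $S_0$ of those $t$ for which the conclusion fails has positive outer measure. We discard the countably many $t$ with $k_t\cdot\gamma\in2\pi\Z$. For each remaining $t\in S_0$, choose an eigenvalue $\lambda(t)$, not a threshold, that has an eigenfunction $\psi$ with $\langle\pp_{k_t}\psi,\psi\rangle=0$.

Let $S$ and $\tilde\lambda$ be given by Lemma~\ref{lem:select}. By part (iv) of that lemma, $\tilde\lambda'=0$ on $S$. After moving $k_*$ along the line we may assume that $0\in S$. Then Propositions~\ref{pr:log} and~\ref{pr:flat} both apply at $(k_0,\lambda_0)$.

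For $t\in S$, the functions $\psi_t$ of \eqref{eq:psi} satisfy
\[
A(k_t,\lambda_0)\psi_t=\mu(t)\varrho\psi_t,\qquad\|\varrho\psi_t\|_{H^{-1}_s}\leq C.
\]
They are also bounded below, because
\[
1=\langle\varrho\psi_t,\psi_0\rangle\lesssim\|\psi_t\|_{H^1_{-s}}\|\psi_0\|_{L^2_s}.
\]
Taking $u=\psi_t$ in Proposition~\ref{pr:log} and using Proposition~\ref{pr:flat}, we find
\[
|\Theta(t)|\leq C|\mu(t)|\leq Ce^{-c/|t|}
\]
for all small $t\in S\setminus\{0\}$.

The set of $t$ where $|\Theta(t)|\leq Ce^{-c/|t|}$ is measurable, and it has density one at the origin since $S$ has outer density one there. It therefore fills at least half of $[2^{-j-1},2^{-j}]$ for all large $j$, and the integral of $1/|t|$ over it diverges. This contradicts $\log|\Theta|\in L^1(-\eta,\eta)$. \qed

\subsection{Proof of Theorem~\ref{th:ac}}
Let $\mathcal N\subset\R$ be a Borel set of measure zero. We must show that $\ind_{\mathcal N}(\cH)=0$. We use the following consequence of the area formula: if $h:\R\to\R$ is locally Lipschitz, then $h'=0$ almost everywhere on $h^{-1}(\mathcal N)$.

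Suppose that $\ind_{\mathcal N}(\cH)\neq0$. Then the measurable set of those $k$ with $\ind_{\mathcal N}(\cH(k))\neq0$ has positive measure. By Fubini's theorem there is a line $k_t=k_*+te$ for which
\[
S_0\coloneqq\big\{t\in\R:\ind_{\mathcal N}(\cH(k_t))\neq0\big\}
\]
has positive measure. By Corollary~\ref{cor:fibre}, for every $t\in S_0$ the operator $\cH(k_t)$ has an eigenvalue $\lambda(t)\in\mathcal N$.

For each $\nu\in\Gamma^*$, the derivative of $t\mapsto|k_t+\nu|^2$ vanishes at a single point, so $|k_t+\nu|^2\notin\mathcal N$ for almost every $t$. After removing a null set from $S_0$, we may thus assume that $\lambda(t)$ is never a threshold.

Let $S$ and $\tilde\lambda$ be given by Lemma~\ref{lem:select}. Since $S\subset\tilde\lambda^{-1}(\mathcal N)$, we have $\tilde\lambda'=0$ almost everywhere on $S$. By Lemma~\ref{lem:select}(iv), for all $t$ in a set of positive outer measure, $\cH(k_t)$ has a guided state $\psi$ with $\langle\pp_{k_t}\psi,\psi\rangle=0$. This contradicts Theorem~\ref{th:vel}. Hence $\ind_{\mathcal N}(\cH)=0$, and the spectrum of $\cH$ is purely absolutely continuous. \qed

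\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{2} (1975), 151--218.

\bibitem{CCPZ} M. Ca\~nizares, P. Caro, I. Parissis, and T. Zacharopoulos, \emph{The initial-to-final-state inverse problem with critically-singular potentials}, arXiv:2602.12122 (2026).

\bibitem{CG} P. Caro and A. Garc\'ia, \emph{Scattering with critically-singular and $\delta$-shell potentials}, Comm. Math. Phys. \textbf{379} (2020), 543--587.

\bibitem{CR} P. Caro and A. Ruiz, \emph{The initial-to-final-state inverse problem with unbounded potentials and Strichartz estimates}, arXiv:2512.04796 (2025).

\bibitem{DS} E. B. Davies and B. Simon, \emph{Scattering theory for systems with different spatial asymptotics on the left and right}, Comm. Math. Phys. \textbf{63} (1978), 277--301.

\bibitem{EF} P. Exner and R. L. Frank, \emph{Absolute continuity of the spectrum for periodically modulated leaky wires in $\R^3$}, Ann. Henri Poincar\'e \textbf{8} (2007), 241--263.

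\bibitem{Fa} L. D. Faddeev, \emph{Increasing solutions of the Schr\"odinger equation}, Dokl. Akad. Nauk SSSR \textbf{165} (1965), 514--517.

\bibitem{Fi} N. D. Filonov, \emph{Absence of eigenvalues in the spectra of operators with partially periodic coefficients}, Algebra i Analiz \textbf{33} (2021); English translation in St. Petersburg Math. J. \textbf{33} (2022).

\bibitem{FK} N. Filonov and F. Klopp, \emph{Absolute continuity of the spectrum of a Schr\"odinger operator with a potential which is periodic in some directions and decays in others}, Doc. Math. \textbf{9} (2004), 107--121; erratum, 135--136.

\bibitem{FK2} N. Filonov and F. Klopp, \emph{Absolutely continuous spectrum for the isotropic Maxwell operator with coefficients that are periodic in some directions and decay in others}, Comm. Math. Phys. \textbf{258} (2005), 75--85.

\bibitem{FS} R. L. Frank and R. G. Shterenberg, \emph{On the scattering theory of the Laplacian with a periodic boundary condition. II. Additional channels of scattering}, Doc. Math. \textbf{9} (2004), 57--77.

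\bibitem{FH} R. Froese and I. Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. \textbf{87} (1982), 429--447.

\bibitem{HR} V. Hoang and M. Radosz, \emph{Absence of bound states for waveguides in two-dimensional periodic structures}, J. Math. Phys. \textbf{55} (2014), 033506.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators II}, Springer, Berlin, 1983.

\bibitem{KRS} C. E. Kenig, A. Ruiz, and C. D. Sogge, \emph{Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. \textbf{55} (1987), 329--347.

\bibitem{Ku} P. Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. \textbf{53} (2016), 343--414.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics IV: Analysis of operators}, Academic Press, New York, 1978.

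\bibitem{Sh} Z. Shen, \emph{On absolute continuity of the periodic Schr\"odinger operators}, Internat. Math. Res. Notices (2001), no.~1, 1--31.

\bibitem{Th} L. E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. \textbf{33} (1973), 335--343.

\end{thebibliography}

\end{document}
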